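\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Crem}{\operatorname{Crem}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title[Birational actions of minimal dimension]{Birational actions of $\Aut(F_n)$ and $\Out(F_n)$ of minimal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $n\geqslant 5$ and in characteristic zero, the least dimension of a variety with a faithful birational action is $3n-2$ for $\Aut(F_n)$ and $3n-3$ for $\Out(F_n)$. The same values hold for all subgroups of finite index.
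\end{abstract}

\maketitle

\section{Introduction}

Let $F_n$ be the free group of rank $n$. Formanek and Procesi \cite{FP} showed that $\Aut(F_n)$ is not linear for $n\geqslant 3$, and hence $\Out(F_n)$ is not linear for $n\geqslant 4$. Both groups nevertheless act faithfully on algebraic varieties. By a theorem of Horowitz \cite{Horowitz}, for $n\geqslant 3$ the group $\Out(F_n)$ acts faithfully on the $SL_2$-character variety of $F_n$, which has dimension $3n-3$.

Throughout the paper, varieties are irreducible and defined over an algebraically closed field $\Bbbk$ of characteristic zero. Following Popov \cite{Popov1}, let $\Var(S)$ be the least dimension of a variety whose automorphism group contains the group $S$, and let $\Crem(S)$ be the least $d$ such that $S$ embeds into the Cremona group $\operatorname{Bir}(\mathbb{P}^d)$. Popov posed the problem of finding these minima (\cite{Popov1}, question (Q2)) and studied it for $S=\Aut(F_n)$. He obtained the upper bound $3n$ in \cite{Popov1} and lowered it to $3n-1$ in \cite{Popov2}.

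The main tool for lower bounds is the $p$-adic method of Cantat and Xie \cite{CX}. They used it to find the least dimension of a faithful birational action of $SL_n(\Z)$, and Abboud \cite{Abboud} developed it for nilpotent groups. As noted in \cite{Popov1}, the method also gives a lower bound for $\Aut(F_n)$. We know of no matching upper and lower bounds for either $\Aut(F_n)$ or $\Out(F_n)$, even asymptotically.

Our main results (Theorems 6.1 and 6.2) solve the problem:
\begin{align*}
\Var(\Aut(F_n))=\Crem(\Aut(F_n))&=3n-2\qquad (n\geqslant 4),\\
\Var(\Out(F_n))=\Crem(\Out(F_n))&=3n-3\qquad (n\geqslant 5).
\end{align*}
The lower bounds apply to birational actions of all subgroups of finite index, on all varieties. In particular, the character variety is a smallest faithful model for $\Out(F_n)$. We do not settle the smaller values of $n$.

We follow the plan by which Sysoeva \cite{S20} ruled out irreducible representations of the braid group $B_n$ of dimension $n+1$. She attaches to each generator the subspace $\im(\rho(\sigma_i)-1)$. Commuting generators preserve each other's subspaces, and conjugate generators have subspaces of equal dimension. After a reduction theorem, the pattern of intersections of these subspaces, recorded by the {\it friendship graph} of \cite{S01}, controls the dimension of their sum. Here $\rho(\sigma_i)-1$ is replaced by the logarithm of a $p$-adic analytic map, which is a vector field, and the generators are replaced by commuting free subgroups. Our Reduction Theorem (Theorem 3.4) extracts from an arbitrary faithful action a family of linear representations of a large free factor of $F_n$. Its proof uses the relation behind the theorem of Formanek and Procesi: the diagonal of two commuting free subgroups can be conjugate to one of them.

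Section 2 sets up the vector fields and the subgroups. Section 3 contains the Reduction Theorem. In section 4 we study friendship among the commuting subgroups and show that their vector fields span at least $4$ dimensions for $\Aut(F_n)$, and at least $6$ for $\Out(F_n)$. In section 5 we show that traces supply all the remaining dimensions. Section 6 combines these counts with examples.

\section{Notation and Preliminary Results}

We use the following known results to pass from birational to regular actions.

\st{Theorem 2.1.} (a) $\Aut(F_n)$ has Kazhdan's property (T) for $n\geqslant 4$ (\cite{KNO} for $n=5$, \cite{KKN} for $n\geqslant 6$, and the preprint \cite{Nitsche} for $n=4$). Hence so do $\Out(F_n)$ and the subgroups of finite index in both groups.

(b) (\cite{Cornulier}, Theorem 1.1; also \cite{LU}.) A birational action of a group with property (T) on a variety is birationally conjugate to an action by automorphisms of a variety.

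\medskip
For an odd prime $p$ and an integer $d$, let $\cT=\Q_p\langle z_1,\dots,z_d\rangle$ be the algebra of power series whose coefficients tend to $0$. We give it the Gauss norm, with unit ball $\cT^\circ$. Let $K$ be the fraction field of $\cT$, and let
$$V=K\partial_1\oplus\dots\oplus K\partial_d$$
be the Lie algebra of vector fields. Its $K$-dual is $V^*$, and $\perp$ denotes annihilators. Let $\cD$ be the group of continuous $\Q_p$-algebra automorphisms $\gamma$ of $\cT$ with $\gamma(z_i)\in z_i+p\cT^\circ$ for all $i$. It acts on $K$, and semilinearly on $V$ (by $\gamma\cdot v=\gamma v\gamma^{-1}$) and on $V^*$.

The next lemma is the starting point of \cite{CX}; we recall its proof.

\st{Lemma 2.2.} Suppose that a finitely generated group acts faithfully by automorphisms on a variety $Z$ of dimension $d$. Then, for some odd prime $p$, a subgroup of finite index embeds into $\cD$.

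\begin{proof}
Replace $Z$ by its smooth locus and choose a point $o$. The variety, the point and the action have a smooth model over a finitely generated subring of $\Bbbk$. This subring embeds into $\Z_p$ for infinitely many $p$ (see \cite{Cassels}). We get a smooth $\Z_p$-scheme $\mathcal Z$ with a section $o$, and the completed local ring at the reduction of $o$ is $\Z_p[[u_1,\dots,u_d]]$.

The subgroup acting trivially on the finite set $\mathcal Z(\Z/p^2)$ has finite index. It acts on the completed local ring, faithfully because $Z$ is irreducible. Its elements are given by power series with constant term $0$ modulo $p^2$ and with linear part the identity modulo $p$. The substitution $u_i=pz_i$ turns them into elements of $\cD$.
\end{proof}

As an operator on $\cT$, every $\gamma\in\cD$ satisfies $\|\gamma-1\|\leqslant 1/p$. Thus $X_\gamma=\log\gamma$ converges, $\|X_\gamma\|\leqslant 1/p$, and $\gamma^j=\exp(jX_\gamma)$ for $j\in\Z$. This is the flow of Bell and Poonen (see \cite{Poonen}). A power series that converges on $\Z_p$ is determined by its values on $\Z$, so in identities valid for all $j\in\Z$ we may compare the terms linear in $j$. For example, $\gamma^j(fg)=\gamma^j(f)\gamma^j(g)$ shows that $X_\gamma$ is a continuous derivation. So $X_\gamma\in\bigoplus\cT\partial_i\subseteq V$.

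Lie algebras are over $\Q_p$ unless another field is named. The superscript $(j)$ denotes the $j$-th term of the derived series.

\st{Lemma 2.3.} Let $\gamma,\delta\in\cD$, and let $U$ be a $K$-subspace of $V$.

(a) $\gamma\cdot X_\delta=X_{\gamma\delta\gamma^{-1}}$. If $\gamma$ and $\delta$ commute, then $[X_\gamma,X_\delta]=0$ and $X_{\gamma\delta}=X_\gamma+X_\delta$.

(b) For $f\in K$, we have $\gamma f=f$ if and only if $X_\gamma f=0$.

(c) Let $H\leqslant\cD$, and let $\fh$ be a Lie subalgebra of $\bigoplus\cT\partial_i$ containing $X_h$ for all $h\in H$. If $\fh^{(j)}\subseteq U$, then $X_h\in U$ for all $h\in H^{(j)}$. In particular, if $\fh$ is solvable, then so is $H$.

(d) If $v\in\bigoplus\cT\partial_i$ and $\gamma^j\cdot v-v\in U$ for all $j\in\Z$, then $[X_\gamma,v]\in U$. In particular, $\gamma\cdot U=U$ implies $[X_\gamma,U]\subseteq U$.

\begin{proof}
Part (a) is clear. For (b), write $f=P/Q$ with $P,Q\in\cT$. If $\gamma f=f$, take the linear term of $Q\gamma^j(P)=P\gamma^j(Q)$. If $X_\gamma f=0$, then $QX_\gamma^i(P)=PX_\gamma^i(Q)$ for all $i$, and we sum the exponential series.

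The set $U\cap\bigoplus\cT\partial_i$ is defined by linear equations over $\cT$, so it is closed. The Campbell--Hausdorff series converges for operators of norm at most $1/p$ (\cite{Bourbaki}, Chapter II, \S 8). It shows, by induction on $j$, that $X_h$ lies in the closure of $\fh^{(j)}$ for $h\in H^{(j)}$. This gives (c). For (d), substitute $\gamma^j\cdot v-v=\exp(j\operatorname{ad}X_\gamma)v-v$ into the equations of $U$ and take the linear term.
\end{proof}

\st{Lemma 2.4.} Let $\fa\subseteq V$, and let $k$ be the subfield of $K$ annihilated by $\fa$. Let $W$ be a finite-dimensional $K$-space of $K$-valued functions on a set, stable under applying elements of $\fa$ to the values. Then there are points $s_i$ and a basis $(f_i)$ of $W$ such that $f_i(s_j)=\delta_{ij}$ and every $f_i$ takes values in $k$.

\begin{proof}
Choose points whose evaluations form a basis of $W^*$, and let $(f_i)$ be the dual basis. For $Y\in\fa$, the function $Y\circ f_i\in W$ vanishes at every $s_j$, so it is zero.
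\end{proof}

From here to the end of section 5 we assume the following.

\medskip
\begin{tabular}{cl}
 & Either $G=\Aut(F_n)$ and $r=n-1$ ({\bf Case I}),\\
{\bf ($\bigstar$)} & or $G=\Out(F_n)$ and $r=n-2$ ({\bf Case II}); and $r\geqslant 3$.\\
 & A normal subgroup $\Gamma$ of finite index in $G$ is embedded in $\cD$.
\end{tabular}
\medskip

For $g\in G$ put $X_g=\frac1m X_{g^m}$, where $m=[G:\Gamma]$. These fields have uniformly bounded norms. The first formula of Lemma 2.3(a) holds for $\gamma\in\Gamma$ and $\delta\in G$, and the other two hold for all commuting elements of $G$.

\st{Definition 2.5.} Let $A=F_r$. A {\bf copy} is an injective homomorphism $\theta:A\to G$. Let $\fa_\theta$ be the Lie algebra generated by the fields $X_{\theta(w)}$, $w\in A$. Define
$$\im(\theta)=K\fa_\theta\subseteq V,\qquad \rk(\theta)=\dim_K\im(\theta).$$

By Lemma 2.3(c), $\fa_\theta$ is not solvable. Two copies {\it commute} if $\theta_1(A)$ and $\theta_2(A)$ commute elementwise. In that case $\theta_1\theta_2:w\mapsto\theta_1(w)\theta_2(w)$ is again a copy.

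Write an ordered basis of $F_n$ as $(a_1,\dots,a_r,x)$ in Case I and as $(a_1,\dots,a_r,x,y)$ in Case II. We identify $A$ with $\langle a_1,\dots,a_r\rangle$ and put $C=A*\langle x\rangle$. Extension by the identity gives $\Aut(A)\leqslant\Aut(C)\leqslant G$. For a letter $e$ among $x^{\pm1}$, $y^{\pm1}$ and for $w\in A$, let $\theta_e(w)$ send $e$ to $ew$ and fix the basis elements other than $e^{\pm1}$. Put $R=\theta_x$ and $L=\theta_{x^{-1}}$.

For $c\in C$, let $I(c)$ be conjugation by $c$ in Case I. In Case II, let $I(c)$ fix $C$ and send $y$ to $yc$. In both cases $I:C\to G$ is an injective homomorphism, and
\begin{equation}\label{eqI}
\phi\, I(c)\,\phi^{-1}=I(\phi(c))\qquad\text{for }\phi\in\Aut(C).
\end{equation}
As a copy, $I$ means the restriction to $A$.

The {\bf standard copies} of the basis are $L,R,I$ in Case I, and $L,R,\theta_{y^{-1}}$ and $\theta_y=I$ in Case II. They commute pairwise. Conjugation by an element of $G$ takes them to the standard copies of another basis.

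\st{Lemma 2.6.} (a) $I(x)^{-1}R\,I(x)=IR$ and $I(x)L\,I(x)^{-1}=IL$.

(b) In Case II, let $e,f$ be letters with $e\neq f^{\pm1}$. Then $\theta_e\theta_f$ and $\theta_{f^{-1}}$ are two distinct standard copies of one basis. Also, $\theta_e\theta_f\theta_{f^{-1}}$ is a standard copy of some basis.

\begin{proof}
By \eqref{eqI}, $R(w)I(x)=I(xw)R(w)$ and $L(w)I(x^{-1})=I(x^{-1}w)L(w)$. This is (a). For (b), put $f'=fe^{-1}$, and let $\theta'$ refer to the basis $(a_1,\dots,a_r,e,f')$. Then $\theta_e\theta_f=\theta'_e$ and $\theta_{f^{-1}}=\theta'_{(f')^{-1}}$. Applying the same step to the letters $e$ and $(f')^{-1}$ gives the last assertion.
\end{proof}

\section{The Reduction Theorem}

In this section we construct a faithful linear representation of $A$ over $K$ from the vector fields of the copy $I$. The basis of $F_n$ is arbitrary.

Let $\cF$ be the $K$-space of all functions $A\to K$. For $\phi\in\Aut(A)$ and $\gamma\in\Gamma$, put
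$$c_\phi f=f\circ\phi^{-1},\qquad \sigma_\gamma f=\gamma\circ f.$$
The operators $c_\phi$ are $K$-linear, the operators $\sigma_\gamma$ are semilinear, and the two families commute with each other. For $g\in A$, write $c_g$ for the operator attached to conjugation by $g$. These operators make $\cF$ a $K[A]$-module. Let $\cF_0$ be the sum of its finite-dimensional submodules. It is stable under all $c_\phi$ and $\sigma_\gamma$.

\st{Lemma 3.1.} The module $\cF/\cF_0$ has no nonzero finite-dimensional submodule.

\begin{proof}
Suppose that $M=K[A]f$ has finite-dimensional image in $\cF/\cF_0$. Choose a finite-dimensional subspace $S\subseteq M$ with $f\in S$ and $M\subseteq S+\cF_0$. Let $S'=S+\sum_i c_{a_i}^{\pm1}S$. The submodule $M_0$ generated by $S'\cap\cF_0$ is finite-dimensional, and $S'\subseteq S+M_0$. Therefore $S+M_0$ is a finite-dimensional submodule containing $f$, and $f\in\cF_0$.
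\end{proof}

For a copy $\theta$ and $\alpha\in V^*$, define $\alpha_\theta\in\cF$ by $\alpha_\theta(w)=\alpha(X_{\theta(w)})$. Consider the subspace
$$\Phi(\theta)=\{\alpha\in V^*:\ \alpha_\theta\in\cF_0\}.$$
It contains $\im(\theta)^\perp$. For $\gamma\in\Gamma$, Lemma 2.3(a) gives $\Phi(\gamma\theta\gamma^{-1})=\gamma\Phi(\theta)$, and also
\begin{equation}\label{equiv}
\gamma\theta\gamma^{-1}=\theta\circ\phi\quad\Longrightarrow\quad(\gamma\alpha)_\theta=\sigma_\gamma c_\phi\,\alpha_\theta.
\end{equation}

\st{Lemma 3.2.} If the copies $\theta_1$ and $\theta_2$ commute, then
$$\Phi(\theta_1\theta_2)=\Phi(\theta_1)\cap\Phi(\theta_2).$$

\begin{proof}
Let $W_i$ be the image of $\{\alpha_{\theta_i}:\alpha\in V^*\}$ in $\cF/\cF_0$. Since $\alpha_{\theta_1\theta_2}=\alpha_{\theta_1}+\alpha_{\theta_2}$, it suffices to show that $W=W_1\cap W_2$ is zero.

Let $B\leqslant A$ be a subgroup of finite index which both copies map into $\Gamma$. For $g\in B$, write $\sigma_i(g)=\sigma_{\theta_i(g)}$. By \eqref{equiv}, $W_1$ is stable under $\sigma_1(g)c_g$ and under $\sigma_2(g)$, while $W_2$ is stable under $\sigma_2(g)c_g$ and under $\sigma_1(g)$. Hence $W$ is stable under $\sigma_1(g)\sigma_2(g)c_g$. It follows that
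$$\widetilde W=\sum_{g,h\in B}\sigma_1(g)\sigma_2(h)W$$
is stable under $c_g$ for every $g\in B$.

We claim that $\widetilde W$ is finite-dimensional. The sum $\sum_h\sigma_2(h)W$ lies in $W_1$, so finitely many of its terms span it. Thus it lies in a finite sum $\sum_j\sigma_2(h_j)W_2$. The latter space is finite-dimensional and stable under $\sigma_1(B)$, so it contains $\widetilde W$.

Since $B$ has finite index in $A$, the $K[A]$-module generated by $W$ is finite-dimensional. By Lemma 3.1, $W=0$.
\end{proof}

\st{Lemma 3.3.} Let $E=\im(L)\cap\im(R)$. Then $E^\perp\subseteq\Phi(I)$.

\begin{proof}
Put $t=I(x)^{-1}$ and $R_j=t^jRt^{-j}$. By Lemma 2.6(a), $R_{j+1}$ is the product of the commuting copies $t^jIt^{-j}$ and $R_j$. By Lemma 3.2,
$$\Phi(R_0)\supseteq\Phi(R_1)\supseteq\Phi(R_2)\supseteq\cdots.$$
Choose $m\geqslant 1$ with $t^m\in\Gamma$. Then $\Phi(R_m)=t^m\Phi(R_0)$ has the same dimension as $\Phi(R_0)$. Hence $\Phi(R)=\Phi(R_1)=\Phi(I)\cap\Phi(R)$, and so $\im(R)^\perp\subseteq\Phi(R)\subseteq\Phi(I)$.

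The same argument with $t=I(x)$ gives $\im(L)^\perp\subseteq\Phi(I)$. Finally, $E^\perp=\im(L)^\perp+\im(R)^\perp$.
\end{proof}

\st{Theorem 3.4 (The Reduction Theorem).} There is a representation $\rho:A\to GL_N(K)$, with character $\tau(w)=\tr\rho(w)$, which has the following properties.

(a) If $\gamma\in\Gamma$ and $\phi\in\Aut(A)$ satisfy $\gamma I(w)\gamma^{-1}=I(\phi(w))$ for all $w\in A$, then $\gamma(\tau(w))=\tau(\phi(w))$ for all $w\in A$.

(b) For some nonzero $D\in\cT$, the entries of all the matrices $D\rho(w)$ lie in a bounded subset of $\cT$.

(c) $\rho$ is faithful.

\begin{proof}
Let $M$ be the $K[A]$-module generated by $\{\alpha_I:\alpha\in V^*\}\cap\cF_0$. It is finite-dimensional. Put $\rho(g)=c_g|_M$.

(a) By \eqref{equiv}, the operator $S=\sigma_\gamma c_\phi$ preserves the generating subspace of $M$. Moreover, $Sc_gS^{-1}=c_{\phi(g)}$. Thus $S$ is a $\gamma$-semilinear bijection of $M$ with $S\rho(g)S^{-1}=\rho(\phi(g))$. Now take traces.

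(b) After clearing denominators, we can choose a basis $f_1,\dots,f_N$ of $M$ consisting of functions $c_g\alpha_I$, where $\alpha$ has coefficients in $\cT$. The values of the $f_i$ lie in a bounded subset of $\cT$. Choose $w_1,\dots,w_N\in A$ with $D=\det(f_i(w_j))\neq0$. Evaluate $c_gf_i=\sum_l\rho(g)_{li}f_l$ at the points $w_j$ and apply Cramer's rule.

(c) Let $P=\{g\in\ker\rho:I(g)\in\Gamma\}$. This subgroup is normal in $A$ and has finite index in $\ker\rho$. Let $\mathfrak p$ be the Lie algebra generated by the fields $X_{I(g)}$, $g\in P$.

For $g,w\in P$ and $\alpha\in E^\perp$, Lemma 3.3 gives $\alpha_I\in M$, so $\alpha_I(g^jwg^{-j})=\alpha_I(w)$. In other words, $I(g)^j\cdot X_{I(w)}-X_{I(w)}\in E$ for all $j$. By Lemma 2.3(d), $[X_{I(g)},X_{I(w)}]\in E$. The algebra $\mathfrak p$ commutes with $\fa_L$ and $\fa_R$, so it normalizes $E$. Hence $\mathfrak p\cap E$ is an ideal of $\mathfrak p$, and it contains $\mathfrak p^{(1)}$.

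This ideal is abelian. Indeed, let $\xi,\eta\in\mathfrak p\cap E$, and write $\xi=\sum h_iY_i$ with $Y_i\in\fa_L$ linearly independent over $K$. Since $\fa_R$ commutes with $\xi$ and with the $Y_i$, it annihilates the $h_i$. Therefore so does $\eta\in K\fa_R$. Also $[\eta,Y_i]=0$, and we get $[\eta,\xi]=0$.

Thus $\mathfrak p$ is solvable, and so is $P$ by Lemma 2.3(c). A solvable normal subgroup of a nonabelian free group is trivial. So $\ker\rho$ is finite, and therefore trivial.
\end{proof}

\section{Friendship Graphs}

We now bound from below the dimension of the sum of the spaces $\im(\theta)$ over the standard copies of a basis. The terminology is adapted from \cite{S01} and \cite{S20}.

\st{Definition 4.1.} Two commuting copies $\theta$ and $\eta$ are {\bf friends} if $\im(\theta)\cap\im(\eta)\neq0$, and {\bf twins} if $\im(\theta)=\im(\eta)$. The {\bf friendship graph} of a basis has its standard copies as vertices, with an edge between each pair of friends.

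\medskip
In the next two lemmas, $U$ is a $K$-subspace of $V$ which is closed under brackets and is normalized by all the Lie algebras mentioned. We write $\rk_U(\fa)=\dim_K(K\fa+U)/U$. We say that $\fa$ is {\it solvable modulo $U$} if $\fa^{(j)}\subseteq U$ for some $j$.

The first lemma is a form of the classical fact that a transitive Lie algebra of vector fields has a finite-dimensional centralizer.

\st{Lemma 4.2.} Let $\fa,\fb\subseteq V$ be commuting Lie algebras with $\fb\subseteq K\fa+U$. Let $k$ be the subfield of $K$ annihilated by $K\fa+U$. Then $k\fb/(k\fb\cap U)$ is a Lie algebra over $k$ of dimension $\rk_U(\fb)$. In particular, if $\rk_U(\fb)\leqslant2$, then $\fb$ is solvable modulo $U$.

\begin{proof}
Since $\fb$ annihilates $k$, the space $k\fb$ is a Lie algebra over $k$, and $k\fb\cap U$ is an ideal in it. Let $Y_i\in\fb$ form a basis of $(K\fb+U)/U$. For $Y\in\fb$, write $Y\equiv\sum f_iY_i\pmod U$. Taking the bracket with any $X\in\fa$ or $X\in U$ gives $\sum X(f_i)Y_i\in U$. Hence $f_i\in k$, and the $Y_i$ form a $k$-basis of the quotient. Lie algebras of dimension at most $2$ are solvable.
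\end{proof}

\st{Lemma 4.3.} Let $\fa_1,\dots,\fa_s\subseteq V$ be commuting Lie algebras, none of them solvable modulo $U$. Let $\nu$ be the number of indices $i\geqslant2$ such that $\fa_i$ is solvable modulo $U'=U+K\fa_1$. Then $\rk_U(\fa_1)\geqslant3\nu$, and
$$\rk_U(\fa_1+\dots+\fa_s)\geqslant\rk_U(\fa_1)+s-1-\nu\geqslant s.$$

\begin{proof}
For large $j$, the sum $\fb$ of the algebras $\fa_i^{(j)}$ over these $\nu$ indices lies in $U'$. The Lie algebra given by Lemma 4.2 has dimension at most $\rk_U(\fa_1)$, and it contains $\nu$ commuting nonsolvable subalgebras. Their Levi subalgebras have dimension at least $3$ and trivial center, so their sum is direct. Hence $\rk_U(\fa_1)\geqslant\max(1,3\nu)\geqslant1+\nu$.

The subspace $U'$ is closed under brackets and is normalized by all the $\fa_i$. By induction on $s$, the other $s-1-\nu$ algebras span at least $s-1-\nu$ dimensions modulo $U'$.
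\end{proof}

\st{Lemma 4.4.} Let $\theta_1,\dots,\theta_s$ be commuting copies of rank at most $2$, where $s=2$ or $3$. Then $\rk(\theta_1\cdots\theta_s)\geqslant s$.

\begin{proof}
Write $\fa_i=\fa_{\theta_i}$ and $U_i=\sum_{j\neq i}\im(\theta_j)$. Then $\fa_i$ is not solvable modulo $U_i$. Otherwise Lemma 4.2, applied with $U=0$ to a term of the derived series of $\fa_i$, would show that $\fa_i$ is solvable.

Let $\mathfrak L$ be the free Lie algebra on the set $A$, and let $\pi_i:\mathfrak L\to\fa_i$ send $w$ to $X_{\theta_i(w)}$. The Lie algebra of $\theta_1\cdots\theta_s$ is the image of $\pi=\sum\pi_i$. So the space of functions $W=\{\alpha\circ\pi:\alpha\in V^*\}$ has dimension $\rk(\theta_1\cdots\theta_s)$. We may assume that $\dim W\leqslant2$. The space $W$ contains
$$W_i=\{\alpha\circ\pi_i:\ \alpha\in U_i^\perp\}.$$
It suffices to show, for each $j$, that $W_j$ is not contained in $W'=\sum_{i<j}W_i$.

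Let $Y\in\fa_j$, let $i<j$, and let $\alpha\in U_i^\perp$. The form $\alpha'(v)=Y(\alpha(v))-\alpha([Y,v])$ also lies in $U_i^\perp$, and $Y\circ\alpha\circ\pi_i=\alpha'\circ\pi_i$. So Lemma 2.4 applies to $W'$ and $\fa_j$. It gives at most two points $\ell_t\in\mathfrak L$ and a dual basis $(f_t)$ of $W'$, with values in the field $k$ annihilated by $\fa_j$. If $W_j\subseteq W'$, then
$$\pi_j(\ell)\equiv\sum_tf_t(\ell)\,\pi_j(\ell_t)\pmod{U_j}\qquad\text{for all }\ell\in\mathfrak L.$$
Then $k\fa_j/(k\fa_j\cap U_j)$ is a Lie algebra over $k$ of dimension at most $2$. This makes $\fa_j$ solvable modulo $U_j$, which we have excluded.
\end{proof}

For a basis of $F_n$, denote by $\Sigma$ the sum of the spaces $\im(\theta)$ over its standard copies. Since only $\Gamma$ acts on $V$, the dimension of $\Sigma$ may depend on the basis.

\st{Theorem 4.5.} In Case I, $\dim\Sigma\geqslant4$ for some basis.

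\begin{proof}
Suppose that $\dim\Sigma\leqslant3$ for every basis. Apply Lemma 4.3 with $U=0$ to the three standard copies of a basis, taking any one of them, $\theta$, first. We get $\rk(\theta)\leqslant1+\nu\leqslant1+\rk(\theta)/3$. So all standard copies of all bases have rank $1$. By Lemma 4.4, $\rk(IR)\geqslant2$. But $IR$ is a standard copy of some basis by Lemma 2.6(a), a contradiction.
\end{proof}

\st{Theorem 4.6.} In Case II, $\dim\Sigma\geqslant6$ for some basis.

\begin{proof}
Suppose that $\dim\Sigma\leqslant5$ for every basis.

1) {\it In every friendship graph, all vertices have rank at most $3$, and a vertex of rank $3$ has exactly one twin.}

For a vertex $\theta$, Lemma 4.3 gives $\rk(\theta)\leqslant2+\nu\leqslant2+\rk(\theta)/3$. Hence $\rk(\theta)\leqslant3$, and $\rk(\theta)=3$ forces $\nu=1$. In that case exactly one other vertex $\theta'$ satisfies $\fa_{\theta'}^{(j)}\subseteq\im(\theta)$ for some $j$. By Lemma 4.2, $K\fa_{\theta'}^{(j)}$ has dimension at least $3$. Thus $\im(\theta)\subseteq\im(\theta')$, and equality holds because $\rk(\theta')\leqslant3$.

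2) {\it A vertex $\theta$ of rank $3$ has no friend in the graph other than its twin $\theta'$.}

Let $k$ be the field annihilated by $\im(\theta)=\im(\theta')$. By Lemma 4.2, $\mathfrak s=k\fa_\theta$ is a Lie algebra of dimension $3$ over $k$, and $\im(\theta)=K\otimes_k\mathfrak s$. Since $\mathfrak s$ is not solvable, it is simple.

Let $\eta$ be a third vertex, and let $E=\im(\theta)\cap\im(\eta)$. Both $\fa_\theta$ and $\fa_{\theta'}$ normalize $E$. In a basis of $\mathfrak s$, the algebra $\fa_{\theta'}$ acts by differentiating coordinates. By Lemma 2.4, $E$ is spanned by $E\cap\mathfrak s$, which is an ideal of $\mathfrak s$. So if $E\neq0$, then $\im(\theta)\subseteq\im(\eta)$, and $\eta$ is a second twin of $\theta$. This contradicts 1).

3) {\it Some friendship graph has a vertex of rank $3$.}

Otherwise Lemma 4.4 gives $\rk(\theta_x\theta_y\theta_{y^{-1}})\geqslant3$, although this product is a standard copy by Lemma 2.6(b).

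4) Choose a basis with twins $\theta_a,\theta_b$ of rank $3$, where $a,b\in\{x^{\pm1},y^{\pm1}\}$. If $b=a^{-1}$, let $c$ be either of the other two letters. If not, let $c=b^{-1}$. In both cases, Lemma 2.6(b) shows that $\theta_a\theta_c$ and $\theta_b$ are vertices of the friendship graph of a new basis.

By 2), the sum $\im(\theta_a)+\im(\theta_c)$ is direct. Its subspace $\im(\theta_a\theta_c)$ projects onto both summands. So this subspace has dimension at least $3$ and differs from $\im(\theta_a)=\im(\theta_b)$. By 2) for the new basis, $\theta_a\theta_c$ and $\theta_b$ are not friends. Therefore $\dim\Sigma\geqslant3+3$ for the new basis, a contradiction.
\end{proof}

\section{Trace Functions}

Let $\rho$, $\tau$ and $D$ be as in Theorem 3.4. In this section we prove that the differentials $d\tau(w)\in V^*$ span at least $3r-3$ dimensions (Theorem 5.3). By \eqref{eqI} and Theorem 3.4(a),
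\begin{equation}\label{traces}
\phi(\tau(w))=\tau(\phi(w))\qquad\text{for }\phi\in\Aut(A)\cap\Gamma.
\end{equation}

\st{Lemma 5.1.} Let $\iota:SL_2\to GL_N$ be a nontrivial algebraic representation over $\overline{\Q}_p$, and let $g\in GL_N(\overline{\Q}_p)$. Then, for some $q\geqslant1$, the function $h\mapsto\tr\big((\iota(h)g)^q\big)$ is not constant.

\begin{proof}
The fields $\overline{\Q}_p$ and $\mathbb C$ are isomorphic, so we may work over $\mathbb C$. If all these functions are constant, then every $\iota(h)g$ has the eigenvalues of $g$. Choose $\zeta\in\mathbb C^*$ such that no eigenvalue of $g$ is a negative real multiple of $\zeta$. The matrices $(1-s)\iota(h)g+s\zeta$, for $0\leqslant s\leqslant1$, are invertible. Hence $\iota:SU(2)\to GL_N(\mathbb C)$ is null-homotopic.

On the other hand, Cartan's closed bi-invariant $3$-form $\tr(\xi_1[\xi_2,\xi_3])$ pulls back to an invariant $3$-form on $SU(2)$. This form is nonzero, because $\tr(H[E,F])=\tr(H^2)>0$ for the image $(E,H,F)$ of the standard basis of $\mathfrak{sl}_2$. So it has nonzero integral, which contradicts Stokes' theorem.
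\end{proof}

Let $a,b,c$ be three elements of a basis of $A$. For $w\in\langle b,c\rangle$, let $\lambda_w$ and $\mu_w$ be the automorphisms of $A$ which send $a$ to $wa$ and to $aw$ respectively, and which fix the rest of this basis.

\st{Lemma 5.2.} There are integers $m,q\geqslant1$ with the following properties. Put $B=\langle b^m,c^m\rangle$. Then $\lambda_w,\mu_w\in\Gamma$ for $w\in B$, and the commuting Lie algebras $\mathfrak l$ and $\mathfrak m$ generated by the fields $X_{\lambda_w}$ and $X_{\mu_w}$, $w\in B$, satisfy:

(a) no term of the derived series of $\mathfrak l$ or of $\mathfrak m$ annihilates $\tau(a^q)$;

(b) for some $u\in B$ and $e\in\{b^m,c^m\}$, the restrictions of $d\tau((ua)^q)$ and $d\tau((eua)^q)$ to $K\mathfrak l$ are linearly independent.

\begin{proof}
A nonzero element of $\cT$ has a nowhere dense zero set in $\Z_p^d$. By Baire's theorem, there is a point $z_0\in\Z_p^d$ such that $D(z_0)\neq0$ and the specialization $\rho_0:A\to GL_N(\Q_p)$ of $\rho$ at $z_0$ is faithful. By Theorem 3.4(b) its image is bounded. After a change of basis, it lies in $GL_N(\Z_p)$.

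Choose $m$ such that $\lambda_w,\mu_w\in\Gamma$ and $\rho_0(w)\equiv1\pmod p$ for all $w\in B$, and such that the cyclic groups generated by $\rho_0(b^m)$ and $\rho_0(c^m)$ have connected Zariski closures. Then the Zariski closure $H$ of $\rho_0(B)$ is connected.

Let $\fh\subseteq\operatorname{Lie}(H)$ be the $\Q_p$-span of the matrices $\log\rho_0(w)$, $w\in B$. It is stable under conjugation by $\rho_0(B)$, so it is a Lie algebra. Since $\rho_0(B)$ is a nonabelian free group, the Campbell--Hausdorff formula shows that $\fh$ is not solvable. Thus $\fh\otimes\overline{\Q}_p$ contains $\mathfrak{sl}_2$, and this inclusion integrates to a homomorphism $\iota:SL_2\to H$. By Lemma 5.1, we can choose $q$ such that the polynomial
$$f(g)=\tr\big((g\rho_0(a))^q\big)$$
is not constant on $\iota(SL_2)$.

(a) Suppose that $\mathfrak l^{(j)}$ or $\mathfrak m^{(j)}$ annihilates $\tau(a^q)$. By Lemma 2.3(b),(c) and \eqref{traces}, we have $\tau((wa)^q)=\tau((aw)^q)=\tau(a^q)$ for all $w\in B^{(j)}$. So $f$ is constant on the Zariski closure $H^{(j)}$ of $\rho_0(B^{(j)})$. This is impossible, since $H^{(j)}$ contains the perfect group $\iota(SL_2)$.

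(b) Define a polynomial map $\omega:H\to\fh^*$ by letting $\omega(g)(\xi)$ be the derivative of $f$ at $g$ in the direction $g\xi$. We claim that for $u,w\in B$
\begin{equation}\label{deriv}
\big(X_{\lambda_w}\tau((ua)^q)\big)(z_0)=\omega(\rho_0(u))\big(\log\rho_0(w)\big).
\end{equation}
Write $\tau((ua)^q)=P/D$ with $P\in\cT$. By \eqref{traces}, $\lambda_w^j(P/D)=\tau((uw^ja)^q)$ for $j\in\Z$. Therefore
$$(\lambda_w^jP)(z_0)=(\lambda_w^jD)(z_0)\cdot f\big(\rho_0(u)\exp(j\log\rho_0(w))\big).$$
Both sides are power series in $j$ converging on $\Z_p$. Their linear terms give \eqref{deriv}.

Suppose that (b) fails. By \eqref{deriv}, the forms $\omega(g)$ and $\omega(\rho_0(e)g)$ are linearly dependent for $e\in\{b^m,c^m\}$ and $g\in\rho_0(B)$. By density, the same holds for all $g\in H$. The map $\omega$ is not zero, because $f\circ\iota$ is not constant. So the rational map $[\omega]$ from the irreducible variety $H$ to $\mathbb P(\fh^*)$ is invariant under left translation by $\rho_0(B)$, and hence is constant.

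Consequently, a hyperplane of $\fh$, viewed as a space of left-invariant vector fields, annihilates $f|_H$. The annihilator of $f\circ\iota$ in $\mathfrak{sl}_2$ is then a subalgebra of dimension at least $2$, so it contains a Borel subalgebra. Thus $f\circ\iota$ descends to a regular function on $\mathbb P^1$ and is constant. This contradicts the choice of $q$.
\end{proof}

\st{Theorem 5.3.} The forms $d\tau(w)$, $w\in A$, span a subspace of $V^*$ of dimension at least $3r-3$.

\begin{proof}
For a basis $b_1,\dots,b_r$ of $A$, let $\Omega_j$ be the span of the forms $d\tau(w)$ with $w\in\langle b_1,\dots,b_j\rangle$.

1) {\it The basis can be chosen so that $\dim\Omega_2\geqslant3$.}

Apply Lemma 5.2 to $(a,b,c)=(a_1,a_2,a_3)$. After interchanging $a_2$ and $a_3$ if necessary, we have $e=a_2^m$ in part (b). Take $b_1=ua_1$ and $b_i=a_i$ for $i\geqslant2$. Then $\Omega_2$ contains two forms which are independent on $K\mathfrak l$. By Lemma 5.2(a) for the triple $(a_2,a_1,a_3)$, some form $d\tau(a_2^{q'})\in\Omega_2$ is nonzero. This form vanishes on $K\mathfrak l$, because every $\lambda_w$ fixes $a_2$. So the three forms are independent.

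2) {\it For $3\leqslant j\leqslant r$, we have $\dim\Omega_j\geqslant\dim\Omega_{j-1}+3$.}

Apply Lemma 5.2 to $(a,b,c)=(b_j,b_1,b_2)$, and put $U=\Omega_j^\perp$. Being the annihilator of a set of functions, $U$ is closed under brackets. By \eqref{traces}, it is stable under $\lambda_w$ and $\mu_w$ for $w\in B$. So $\mathfrak l$ and $\mathfrak m$ normalize $U$, by Lemma 2.3(d).

By Lemma 5.2, neither $\mathfrak l$ nor $\mathfrak m$ is solvable modulo $U$, and $\rk_U(\mathfrak l)\geqslant2$. Lemma 4.3 now gives $\rk_U(\mathfrak l+\mathfrak m)\geqslant3$, whether $\nu=0$ or $\nu=1$. The automorphisms $\lambda_w$ and $\mu_w$ fix $b_1,\dots,b_{j-1}$, so $\mathfrak l+\mathfrak m\subseteq\Omega_{j-1}^\perp$. Hence $\dim(\Omega_{j-1}^\perp/\Omega_j^\perp)\geqslant3$.

Together, 1) and 2) give $\dim\Omega_r\geqslant3+3(r-2)=3r-3$.
\end{proof}

\section{The Main Theorems}

For the upper bounds we use the theorem of Horowitz \cite{Horowitz}: for $n\geqslant3$, an automorphism of $F_n$ which fixes all the functions $\varrho\mapsto\tr\varrho(w)$ on $\operatorname{Hom}(F_n,SL_2)=SL_2^n$ is inner.

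\st{Theorem 6.1.} Let $n\geqslant4$, and let $S$ be a subgroup of finite index in $\Aut(F_n)$. If $S$ acts faithfully by birational transformations on a variety of dimension $d$, then $d\geqslant3n-2$. Moreover, $\Var(S)=\Crem(S)=3n-2$.

\begin{proof}
By Theorem 2.1 and Lemma 2.2, a subgroup of finite index in $S$ embeds into $\cD$. Passing to its normal core in $\Aut(F_n)$, we are in Case I of ($\bigstar$). Choose a basis as in Theorem 4.5, and apply Theorem 3.4 to this basis.

Let $\theta$ be a standard copy, and let $\theta(g)\in\Gamma$. Conjugation by $\theta(g)$ induces on $I(A)$ either the identity or an inner automorphism. By Theorem 3.4(a), $\theta(g)$ fixes every $\tau(w)$. By Lemma 2.3(b), all the forms $d\tau(w)$ therefore vanish on $\Sigma$. Theorem 5.3 gives
\begin{equation}\label{count}
d\geqslant(3r-3)+\dim\Sigma.
\end{equation}
Since $r=n-1$ and $\dim\Sigma\geqslant4$, we obtain $d\geqslant3n-2$.

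For the upper bound, let $PGL_2$ act on $SL_2^n\times\mathbb P^1$, by conjugation on $SL_2^n$ and in the usual way on $\mathbb P^1$. The group $\Aut(F_n)$ acts on the first factor, and hence on the field of $PGL_2$-invariant rational functions. A general orbit contains exactly one point $(g_1,\dots,g_n,\ell)$ with
$$\ell=\infty,\qquad g_1(\infty)=0,\qquad g_2(\infty)=1.$$
These conditions define the product of $SL_2^{n-2}$ and two cosets of a Borel subgroup. So the invariant field is purely transcendental of degree $3(n-2)+4=3n-2$.

An automorphism acting trivially on this field fixes all traces, so it is conjugation by some $w\in F_n$. It sends the orbit of $(\varrho,\ell)$ to the orbit of $(\varrho,\varrho(w)^{\pm1}\ell)$. A general $\varrho$ has trivial stabilizer in $PGL_2$, so $\varrho(w)=\pm1$ for all $\varrho$. Since $PGL_2(\Bbbk)$ contains $F_n$, we get $w=1$. Thus $\Crem(S)\leqslant3n-2$. By Theorem 2.1, also $\Var(S)\leqslant3n-2$.
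\end{proof}

\st{Theorem 6.2.} Let $n\geqslant5$, and let $S$ be a subgroup of finite index in $\Out(F_n)$. If $S$ acts faithfully by birational transformations on a variety of dimension $d$, then $d\geqslant3n-3$. Moreover, $\Var(S)=\Crem(S)=3n-3$.

\begin{proof}
The proof of \eqref{count} applies in Case II, with a basis chosen as in Theorem 4.6. Now $r=n-2$ and $\dim\Sigma\geqslant6$, so $d\geqslant3n-3$.

By Horowitz's theorem, $\Out(F_n)$ acts faithfully on the field $\Bbbk(SL_2^n)^{PGL_2}$, which has transcendence degree $3n-3$. We recall why this field is rational. For $n=2$ it is the classical field $\Bbbk(\tr g_1,\tr g_2,\tr g_1g_2)$. For general $g_1,g_2$, the matrices $1,g_1,g_2,g_1g_2$ form a basis of the matrix algebra. Each further $g_i$ contributes its four coordinates in this basis, subject to the single equation $\det g_i=1$. This is a smooth quadric over the field above, and it has the rational point $(1,0,0,0)$, so it is rational.

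Thus $\Crem(S)\leqslant3n-3$. By Theorem 2.1, also $\Var(S)\leqslant3n-3$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abboud} M. Abboud, {\it Actions of nilpotent groups on complex algebraic varieties}, arXiv:2201.11004.

\bibitem{Bourbaki} N. Bourbaki, {\it Lie groups and Lie algebras, Chapters 1--3}, Springer, 1989.

\bibitem{CX} S. Cantat, J. Xie, {\it Algebraic actions of discrete groups: the $p$-adic method}, Acta Math. {\bf 220} (2018), 239--295.

\bibitem{Cassels} J. W. S. Cassels, {\it An embedding theorem for fields}, Bull. Austral. Math. Soc. {\bf 14} (1976), 193--198.

\bibitem{Cornulier} Y. Cornulier, {\it Regularization of birational actions of FW groups}, Confluentes Math. {\bf 12} (2020); arXiv:1910.07802.

\bibitem{FP} E. Formanek, C. Procesi, {\it The automorphism group of a free group is not linear}, J. Algebra {\bf 149} (1992), 494--499.

\bibitem{Horowitz} R. Horowitz, {\it Induced automorphisms on Fricke characters of free groups}, Trans. Amer. Math. Soc. {\bf 208} (1975), 41--50.

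\bibitem{KKN} M. Kaluba, D. Kielak, P. W. Nowak, {\it On property (T) for $\Aut(F_n)$ and $SL_n(\Z)$}, Ann. of Math. {\bf 193} (2021), 539--562.

\bibitem{KNO} M. Kaluba, P. W. Nowak, N. Ozawa, {\it $\Aut(F_5)$ has property (T)}, Math. Ann. {\bf 375} (2019), 1169--1191.

\bibitem{LU} A. Lonjou, C. Urech, {\it Actions of Cremona groups on CAT(0) cube complexes}, Duke Math. J. {\bf 170} (2021), 3703--3743.

\bibitem{Nitsche} M. Nitsche, {\it Computer proofs for Property (T), and SDP duality}, arXiv:2009.05134.

\bibitem{Poonen} B. Poonen, {\it $p$-adic interpolation of iterates}, Bull. London Math. Soc. {\bf 46} (2014), 525--527.

\bibitem{Popov1} V. L. Popov, {\it Faithful actions of automorphism groups of free groups on algebraic varieties}, arXiv:2207.08912.

\bibitem{Popov2} V. L. Popov, {\it Embeddings of automorphism groups of free groups into automorphism groups of affine algebraic varieties}, arXiv:2207.13072.

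\bibitem{S01} I. Sysoeva, {\it Dimension $n$ representations of the braid group on $n$ strings}, J. Algebra {\bf 243} (2001), 518--538.

\bibitem{S20} I. Sysoeva, {\it Irreducible representations of braid group $B_n$ of dimension $n+1$}, arXiv preprint, May 2020.

\end{thebibliography}

\end{document}
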